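\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\codim}{codim}

\title{A subcube decomposition inequality for functions\\ on the Hamming cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dimension-free inequality for nonnegative functions on $\cube$. Once a function is averaged over a small random set of coordinates, it splits into pieces which live on subcubes of small codimension and have almost no gradient there.

For random walks this has the following meaning. Start the walk uniformly in a set, of any size, whose points have on average $d$ neighbors outside it. After constant time its law is close in total variation to a mixture of subcubes of codimension polynomial in $d$. The degree of the polynomial is optimal up to a constant factor.
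\end{abstract}

\section{Introduction}

A set with a small boundary is expected to resemble the sets with the smallest one. We study this principle in the discrete cube $\cube$. For a nonempty set $A$, let $\mu(A)=|A|/2^n$, let $\partial A$ be the set of edges leaving $A$, and let $d(A)=|\partial A|/|A|$. The edge-isoperimetric inequality \cite{Harper} states that
\begin{equation}\label{eq:harper}
d(A)\ \ge\ \log_2\frac1{\mu(A)},
\end{equation}
with equality for subcubes. Samorodnitsky \cite{Sam} extended (\ref{eq:harper}) to real-valued functions and interpreted the extension in terms of random walks. He used it to approach the question of how similar a nearly isoperimetric set must be to a subcube.

Much is known when the difference $M$ between the two sides of (\ref{eq:harper}) is bounded. For small $M$ the set is close to one subcube \cite{Ellis}. In general it is within $\eps|A|$ of a union of $2^{2^{O(M/\eps)}}$ subcubes \cite{KellerLifshitz}; see also \cite{KeevashLong}. For sets of constant density, Friedgut's theorem \cite{Friedgut} gives an approximation depending on $2^{O(d(A)/\eps)}$ coordinates. For sets within a constant factor of equality, Kahn and Kalai \cite{KK} conjectured a density increment on a large subcube, and a variant of this was proved in \cite{KLLM}.

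Any approximation of $A$ by subcubes may have to use codimensions exponential in $d(A)$. To see this, take $2^m$ disjoint blocks of $m$ coordinates, and let $A$ consist of the points with no all-$1$ block. Then $d(A)\approx m$, but $A$ has density at most $1/e+o(1)$ in every subcube of codimension $o(2^m)$. We show that a small amount of noise removes this exponential loss, for every set.

The statement is an inequality for functions. Let $x^j$ be the neighbor of $x$ in direction $j$. Expectations of functions on the cube are taken with respect to the uniform measure. For $g\ge0$ and $1\le p\le2$ put
\[
b_j(x)=\frac{|g(x)-g(x^j)|}{g(x)+g(x^j)},\qquad N_p(g)=\E\Big[g\sum_{j=1}^n b_j^{\,p}\Big],
\]
with $0/0=0$. Then $N_2\le N_p\le N_1$, and $N_p(1_A)=|\partial A|/2^n$ for every $p$. The quantity $N_1(g)=\frac12\E\sum_j|g(x)-g(x^j)|$ is the total variation of $g$, while $N_2(g)$ is comparable to the Dirichlet form of $\sqrt g$. The logarithmic Sobolev inequality \cite{Gross} gives
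\begin{equation}\label{eq:LS}
\Ent(g):=\E\, g\ln g-\E g\ln\E g\ \le\ N_2(g).
\end{equation}

A \emph{decomposition} of $g$ is a finite family of pairs $(h,Q)$, where $Q$ is a subcube, $h\ge0$ is supported on $Q$, and $\sum h=g$. We write $N_p(h|Q)$ for the part of $N_p(h)$ that comes from the directions which are free in $Q$. It vanishes exactly when $h$ is constant on $Q$. Charging a price $\lambda$ for each fixed coordinate, we define
\[
K_\lambda(g)=\min\sum_{(h,Q)}\Big(N_2(h|Q)+\lambda\cdot\codim(Q)\cdot\E h\Big),
\]
where the minimum is over all decompositions of $g$. Finally, $g_W$ denotes the average of $g$ over the coordinates in $W\subseteq[n]$, and $W\sim c$ means that each coordinate lies in $W$ independently with probability $c$.

\begin{theorem}\label{thm:main}
For every $1\le p<2$ there is a constant $C$ such that for all $n$, all $g:\cube\to[0,\infty)$ and all $0<c,\lambda\le1$,
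\begin{equation}\label{eq:main}
\E_{W\sim c}\,K_\lambda(g_W)\ \le\ C\,\lambda^{c/C}\,N_p(g).
\end{equation}
\end{theorem}

The trivial decomposition gives the bound $N_p(g)$. By (\ref{eq:main}), the gradient left inside the pieces can be reduced to $\eps N_p(g)$ at the cost of total weighted codimension $\eps^{-O(1/c)}N_p(g)$. The exponent of $\lambda$ has the correct order in $c$, and the inequality is false for $p=2$.

Since the cost is polynomial, we can afford to make the remaining gradient much smaller than $\E g$. The pieces are then nearly constant. Consider the continuous-time random walk in which each coordinate is replaced by a random bit at rate $1$. By a \emph{mixture of subcubes} we mean a convex combination of uniform distributions on subcubes.

\begin{theorem}\label{thm:walk}
Let $d(A)\le d$, where $d\ge1$, and let $0<\tau,\eta\le1$. Start the walk at a uniformly random point of $A$. Its law at time $\tau$ is within total variation distance $\eta$ of a mixture of subcubes of codimension at most
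\[
(2d/\eta)^{C/\tau},
\]
where $C$ is an absolute constant. The exponent is optimal up to the value of $C$.
\end{theorem}

Neither $n$ nor $\mu(A)$ appears in this bound. If $A$ has constant density, the statement follows from hypercontractivity, as in \cite{BKS}, and all the subcubes can use the same coordinates. For a small set there may be no such common coordinates. An example is the union of $2^{m/2}$ subcubes of codimension $m$ on disjoint blocks.

Theorem~\ref{thm:main} also describes the set itself, without noise. It gives the density increment of \cite{KK} for the uniform measure (Corollary~\ref{cor:dense}). It also gives the following approximation.

\begin{theorem}\label{thm:sets}
Let $d(A)\le d$, where $d\ge1$, and let $0<\eps\le1/2$. Put
\[
w=\exp\Big(C\sqrt{d/\eps}\,\log(d/\eps)\Big),
\]
where $C$ is an absolute constant. Then $A$ is within $\eps|A|$ of a union of at most $2^w$ sets, each obtained from a subcube by deleting at most $2^w$ subcubes. All these subcubes have codimension at most $w$.
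\end{theorem}

The approximation is a circuit of depth three. So one more layer replaces the exponent $d/\eps$ in Friedgut's theorem by essentially its square root, and this is optimal up to the logarithm. Converses of this kind to Boppana's bound \cite{Boppana} on the influence of shallow circuits were proposed in \cite{BKS}. Their strong forms are false \cite{OW,RST}.

The decompositions closest to ours are those of Eldan \cite{Eldan} and Austin \cite{Austin}, in which the pieces are near product measures in transportation distance. Nonnegative combinations of subcubes, or conical juntas, are used in \cite{GLMWZ,KMR}. Our proof conditions on random observations, as in the pinning lemmas of \cite{Montanari,RT}. Here the observation is a sparse sample of the directions in which $g$ varies. Its effect on $N_p$ is bounded by a discrete form of Stein's Littlewood--Paley argument \cite{Stein}.

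We derive Theorem~\ref{thm:walk} in Section~\ref{sec:walk} and the results on sets in Section~\ref{sec:sets}. Section~\ref{sec:proof} reduces Theorem~\ref{thm:main} to one estimate, which is proved in Section~\ref{sec:key}.

\section{Theorem~\ref{thm:main} and the random walk}\label{sec:walk}

\begin{lemma}\label{lem:round}
For every $g\ge0$ there is a nonnegative combination $\psi$ of indicators of subcubes of codimension at most $1/\lambda$ such that $\E\psi\le\E g$ and
\[
\|g-\psi\|_1\le\sqrt{2K_\lambda(g)\,\E g}+K_\lambda(g).
\]
\end{lemma}

\begin{proof}
Take an optimal decomposition. Discard the pieces with $\codim Q>1/\lambda$; their total mass is at most $K_\lambda(g)$. Replace every other piece $h$ by its average on $Q$. By Pinsker's inequality and (\ref{eq:LS}) in $Q$, this changes $h$ by at most $\sqrt{2N_2(h|Q)\,\E h}$ in $L^1$. Now sum, using the Cauchy--Schwarz inequality.
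\end{proof}

\begin{proof}[Proof of the bound in Theorem~\ref{thm:walk}]
Let $g=1_A/\mu(A)$, so that $\E g=1$ and $N_1(g)\le d$. At time $\tau$ the walk has density $\E_{W\sim c}\,g_W$, where $c=1-e^{-\tau}\ge\tau/2$. By (\ref{eq:main}) we have $\E_WK_\lambda(g_W)\le\eta^2/8$ for some $\lambda$ with $1/\lambda\le(2d/\eta)^{O(1/\tau)}$. Apply Lemma~\ref{lem:round} to each $g_W$ and average over $W$. The resulting function is within $\eta$ of the density in $L^1$, and its mass is at most $1$. Adding a constant to make the mass $1$ gives a mixture at total variation distance at most $\eta$.
\end{proof}

The proof applies to any starting density with $N_1(g)\le d$. Conversely, a mixture of subcubes of codimension at most $w$ has a density with $N_1\le w$. So, up to noise and a polynomial change of parameters, these mixtures are exactly the distributions with small $N_1$.

The next example completes the proof of Theorem~\ref{thm:walk}.

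\begin{example}
Fix $0<c\le2/3$, which covers all $\tau\le1$, and let $m$ be large. Put $\rho=(1-c/2)^m$ and $k=\lceil256/\rho^2\rceil$. Take $k2^m$ disjoint blocks of $m$ coordinates, and let $A$ be the set of points with no all-$1$ block. Then $d(A)\le2km\le e^{3cm}$.

Let $Z$ count the all-$1$ blocks. After the noise the blocks are still independent, and
\[
\E Z=k\,\frac{1-\rho}{1-2^{-m}}\le k(1-\rho/2).
\]
In a subcube of codimension at most $2^m$, the untouched blocks alone contribute a binomial variable with mean between $k-1$ and $k$. Both binomials have variance at most $k$, and $k\rho/4\ge4\sqrt k$. By Chebyshev's inequality, the event $Z\le k(1-\rho/4)$ has probability at least $8/9$ for the walk and at most $1/9$ in each such subcube.

An approximation within $1/2$ therefore needs codimension greater than $2^m\ge d(A)^{1/(5c)}$. It also follows that the exponent of $\lambda$ in (\ref{eq:main}) cannot exceed $5c$.
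\end{example}

\begin{example}
The density $g(x)=\prod_j\big(1+(2x_j-1)/\sqrt n\big)$ has $N_2(g)=1$. After the noise, $n^{-1/2}\sum_j(2x_j-1)$ is asymptotically normal with mean $1-c$. Under any mixture of subcubes of codimension $o(\sqrt n)$ it is asymptotically standard normal. By Lemma~\ref{lem:round}, inequality (\ref{eq:main}) fails for $p=2$.
\end{example}

\section{Near-isoperimetric sets and subcubes}\label{sec:sets}

We begin with sets that attain (\ref{eq:harper}) up to a constant factor.

\begin{corollary}\label{cor:dense}
For all $L\ge1$ and $0<\gamma\le1$ there is $L'$ with the following property. If $d(A)\le L\log_2(1/\mu(A))$, then $A$ has density at least $\mu(A)^\gamma$ in some subcube of codimension at most $L'\log_2(1/\mu(A))$.
\end{corollary}

\begin{proof}
Let $g=1_A/\mu(A)$, $d=d(A)$ and $c=\gamma/(3L)$. Choose $\lambda$ so that $C\lambda^{c/C}=c$ in (\ref{eq:main}), with $p=1$. Let $W\sim c$ and $u=(1_A)_W$. Applying (\ref{eq:LS}) in the coordinates of $W$ gives
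\[
\E_W\,\E\big[g_W\ln(1/u)\big]=\E_W\big[\Ent(g)-\Ent(g_W)\big]\le cd.
\]
Let $(h,Q)$ be a piece of an optimal decomposition of $g_W$, and let $\rho_Q$ be the average of $u$ on $Q$. This is the density of $A$ in the subcube obtained from $Q$ by freeing the coordinates in $W$. By Jensen's inequality and (\ref{eq:LS}) in $Q$,
\[
\E h\cdot\ln(1/\rho_Q)\le\E\big[h\ln(1/u)\big]+N_2(h|Q).
\]
Sum over the pieces and average over $W$. The mean of $\ln(1/\rho_Q)+\lambda\codim Q$, with weights $\E h$, is at most $2cd\le\gamma\ln(1/\mu(A))$. Some piece is no worse than the mean, so we may take $L'=1/\lambda$.
\end{proof}

If $A$ is increasing, all the fixed coordinates may be set to $1$. For $\mu(A)\le1/2$ this gives Conjecture 6(a) of \cite{KK} in the case of the uniform measure.

We turn to Theorem~\ref{thm:sets}, which uses the polynomial rate in (\ref{eq:main}). Let $f=1_A$, $\alpha=\mu(A)$ and $B=100d/\eps$. Let $T$ be the noise operator that flips each coordinate with probability $1/B$, and put
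\[
F=Tf,\qquad v_i(x)=|f(x)-f(x^i)|,\qquad \Delta_i(x)=|F(x)-F(x^i)|.
\]
Then $\Delta_i\le Tv_i$, and
\begin{equation}\label{eq:F}
\sum_i\E\Delta_i\le\sum_i\E v_i\le2d\alpha,\qquad \|F-f\|_2^2\le\|F-f\|_1\le2d\alpha/B.
\end{equation}
The first step covers the edges along which $F$ changes.

\begin{lemma}\label{lem:cover}
There are $s=\exp(O(\sqrt B\log B))$ and sets $P_1,\dots,P_n$ with the following properties. Each $P_i$ is a union of subcubes of codimension at most $s$ in which the coordinate $i$ is free. The measures of these subcubes, over all $i$, sum to at most $s\alpha$. Moreover,
\[
U:=\sum_i\E\big[\Delta_i^2\,(1-1_{P_i})\big]\le15d\alpha/B.
\]
\end{lemma}

\begin{proof}
Fix $x$ and let $y$ be its noisy copy. Then $F(x^i)-F(x)=\E_y[f(y)\xi_i]$, where $1+\xi_i$ is the likelihood ratio of the noise from $x^i$ to the noise from $x$. The variables $\xi_i$ are independent, with mean zero and variance at most $B$. Bessel's inequality gives $\sum_i\Delta_i(x)^2\le B$.

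Let $g_i=(\Delta_i-1/B)_+$, a function that does not depend on $x_i$. At each point at most $B^3$ of the $g_i$ are nonzero. Since $|g_i(x)-g_i(x^l)|\le\Delta_l(x)+\Delta_l(x^i)$,
\[
\sum_iN_1(g_i)\le2\sum_{i,l}\E\big[1_{g_i>0}\,\Delta_l\big]\le4B^3d\alpha\le B^4\alpha.
\]
Let $c=B^{-1/2}$ and $W\sim c$. By (\ref{eq:main}) there is $\lambda$ with $\ln(1/\lambda)=O(\sqrt B\log B)$ for which $\sum_i\E_WK_\lambda((g_i)_W)\le B^{-20}\alpha$. Lemma~\ref{lem:round} gives functions $\psi_{i,W}$ such that
\[
e_i:=\E_W\|(g_i)_W-\psi_{i,W}\|_1\quad\text{satisfy}\quad\sum_ie_i\le B^{-9}\alpha.
\]
By averaging, we may assume that $\psi_{i,W}$ and its subcubes do not involve the coordinates in $W\cup\{i\}$. Put
\[
\psi_i=\E_W\psi_{i,W},\qquad a=B^{-10/c},\qquad \nu=aB^{-11},\qquad H_i=\{\Delta_i\ge2/B,\ \psi_i<\nu\}.
\]
We claim that $\sum_i\mu(H_i)\le B^{-2}\alpha$.

Fix $i$ and let $u=(1_{H_i})_W$. Since $1_{H_i}\le Bg_i$, we have $u\le B(g_i)_W$ and $\mu(H_i)\le B\,\E v_i$. The operator $T^2$ can be realized by choosing $W$ and flipping each of its coordinates with a certain probability $\sigma\in[c,2c]$. By hypercontractivity \cite{Bonami}, a uniform point and its $\sigma$-noisy copy both lie in a given set of density $u$ with probability at most $u^{1/(1-\sigma)}$. Applying this with the coordinates outside $W$ fixed gives
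\[
\|T1_{H_i}\|_2^2\le\E_W\E\,u^{1+c}\le B^{-10}\mu(H_i)+\E_W\E\big[u\,1_{u\ge a}\big].
\]
In the last term, the points with $\psi_{i,W}\ge a/(2B)$ contribute at most $(2B/a)\E[1_{H_i}\psi_i]\le2B^{-10}\mu(H_i)$. At the remaining points with $u\ge a$ we have $(g_i)_W-\psi_{i,W}\ge u/(2B)$, so they contribute at most $2Be_i$. Hence $\sum_i\|T1_{H_i}\|_2^2\le3B^{-8}\alpha$. The claim follows from
\[
\frac2B\sum_i\mu(H_i)\le\sum_i\langle T1_{H_i},v_i\rangle\le\sqrt{3B^{-8}\alpha\cdot2d\alpha}.
\]

Write $\psi_i=\sum_Qa_Q1_Q$, and put each $Q$ into $P_i$ independently with probability $\min(1,Ba_Q/\nu)$. A point with $\psi_i\ge\nu$ is missed with probability at most $e^{-B}$. Thus the expectation of $U$ is at most
\[
\frac2B\cdot2d\alpha+B^{-2}\alpha+e^{-B}\cdot2d\alpha\le5d\alpha/B.
\]
The expected sum of the measures of the chosen subcubes is at most $2d\alpha B/\nu$. With positive probability both quantities are at most three times these bounds. Take $s=\max(1/\lambda,B^2/\nu)$.
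\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Given $x,z\in\cube$, move from $x$ towards $z$ as follows. For $i=1,\dots,n$, replace the $i$-th coordinate by $z_i$ unless the current point lies in $P_i$. In that case call $i$ \emph{blocked}. Let $R$ be the set of blocked coordinates and let $y$ be the final point. Thus $y$ agrees with $x$ on $R$ and with $z$ elsewhere.

Let $x$ and $z$ be independent and uniform. Since $P_i$ is invariant under flipping $i$, step $i$ is a Markov operator $\Pi_i$ that averages over some of the edges in direction $i$. It is an orthogonal projection and preserves the uniform measure. In particular $\E|R|\le s\alpha$.

We now use the union bound for projections of \cite{Sen,Gao}, and include the short argument. Let $F_0=F$, $F_i=\Pi_iF_{i-1}$ and $\theta=\langle F,F-F_n\rangle$. Then
\[
\theta=\sum_i\big\langle(1-\Pi_i)F,(1-\Pi_i)F_{i-1}\big\rangle
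\le\sqrt{U/4}\,\sqrt{\|F\|_2^2-\|F_n\|_2^2}\le\sqrt{U/4}\,\sqrt{2\theta}.
\]
Therefore $\E(F(x)-F(y))^2=2\theta\le U$. Together with (\ref{eq:F}) this gives
\[
\Pr\{f(x)\ne f(y)\}\le\big(2\sqrt2+\sqrt{15}\big)^2d\alpha/B\le\eps\alpha/2.
\]
Also $\Pr\{|R|>k\}\le\eps\alpha/2$ for $k=2s/\eps$. So we can fix $z$ for which the set
\[
A'=\{x:\ |R|\le k,\ y\in A\}
\]
is within $\eps|A|$ of $A$.

The sets $P_i$ use at most $s2^s$ subcubes altogether. Specify $R$, the values of $x$ on $R$, and for each $i\in R$ a subcube of $P_i$ that blocks it. There are at most $(2s2^s+1)^k$ choices, and each determines $y$. Given a choice, the point before step $i$ is $x$ with its first $i-1$ coordinates replaced by known constants. So the conditions for $i\in R$ put $x$ in a subcube of codimension at most $k(s+1)$. The conditions for $i\notin R$ exclude at most $s2^s$ subcubes of codimension at most $s$. Hence $A'$ has the required form with $w=O(s^2/\eps)$.
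\end{proof}

\begin{example}
The square root cannot be improved. By \cite{RST}, there is a function $S$ of $m$ variables, computed by a read-once AND-OR-AND formula, such that every OR-AND-OR circuit agreeing with $S$ on two thirds of the inputs has size $2^{m^{\Omega(1)}}$. Its total influence is $O(\log^2m)$ by \cite{Boppana}.

For small $\eps$, take a subcube $Q$ on new variables with $3\eps<\mu(Q)\le6\eps$, and one more variable $x_0$. Let $1_A=x_0\oplus(1_Q\cdot S)$. Then $\mu(A)=1/2$ and $d(A)\le2+O(\eps\log^2m)$. Any set within $\eps|A|$ of $A$ has a restriction that agrees with $S$ on two thirds of the inputs. So Theorem~\ref{thm:sets} requires $w\ge\exp(\Omega(\sqrt{d/\eps}))$ when $d\ge3$ and $d/\eps$ is large.
\end{example}

It is natural to expect that circuits of depth $D$ allow the exponent $1/(D-1)$ in place of $1/2$. We were not able to prove this for any $D\ge4$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

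Since $N_{3/2}\le N_1$, we may assume $1<p<2$. Constants in this section depend only on $p$.

The contribution of an edge to $N_r$, for $1\le r\le2$, is a continuous, convex and homogeneous function of the two values on that edge. So $N_r$ is subadditive and does not increase under averaging. In particular, pieces with the same subcube may be merged, and the minimum defining $K_\lambda$ is attained. We use three properties of $K_\lambda$.
\begin{enumerate}
\item It is subadditive and homogeneous.
\item It does not increase when a coordinate $j$ is averaged. Indeed, average every piece, and free $j$ in the subcubes that fix it. Hence $\E_{W\sim c}K_\lambda(g_W)$ is nonincreasing in $c$.
\item If $h$ is supported on $Q$, and $h'$ is $h$ viewed as a function of the free coordinates of $Q$, then
\[
K_\lambda(h_W)\le\lambda\codim(Q)\,\E h+\mu(Q)\,K_\lambda(h'_W).
\]
\end{enumerate}

The decomposition is built in steps, each of which halves a combination of $N_2$ and $N_p$. The cost of a step is governed by the rate at which averaging destroys the gradient,
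\[
D_r(g)=\sum_j\big(N_r(g)-N_r(g_{\{j\}})\big).
\]

\begin{lemma}\label{lem:step}
There is $C_0\ge1$ such that for all $0<q\le1/2$, $t\ge1/q$ and $\delta>0$, every $g\ge0$ has a decomposition with
\begin{align}
\sum\codim(Q)\,\E h&\le e^{t+1}\delta^{-2}N_2(g),\label{eq:s1}\\
\sum N_2(h|Q)&\le C_0\Big(qD_2(g)+\frac{N_2(g)}{qt}+\delta^{2-p}N_p(g)\Big),\label{eq:s2}\\
\sum N_p(h|Q)&\le C_0\big(N_p(g)+qD_p(g)\big).\label{eq:s3}
\end{align}
\end{lemma}

\begin{proof}
Assume $\E g=1$ and let $X$ have density $g$. Given $X$, form a random set $S$ by including each $j$ independently with probability $q\,b_j(X)^2$. We write $\mathbf E$ for expectation over $(X,S)$, and $X_{-l}$ for $X$ without its $l$-th coordinate. Put
\[
\beta_l=\mathbf E[2X_l-1\mid X_{-l}],\qquad
\beta_l^S=\mathbf E[2X_l-1\mid X_{-l},S],\qquad
Z_l=|\beta_l^S-\beta_l|\cdot1_{b_l\le1/2}.
\]
Then $|\beta_l|=b_l$ and
\begin{equation}\label{eq:triangle}
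|\beta_l^S|\le2b_l+Z_l.
\end{equation}
In Section~\ref{sec:key} we prove that for $1<r\le2$,
\begin{equation}\label{eq:key}
\mathbf E\sum_lZ_l^r\le C_r\Big(qD_r(g)+\big(qD_r(g)\big)^{r/2}N_r(g)^{1-r/2}\Big).
\end{equation}
The right side is $O(qD_2)$ for $r=2$ and $O(N_p+qD_p)$ for $r=p$.

The functions $g^S(x)=g(x)\Pr\{S\mid X=x\}$ sum to $g$, and $\sum_SN_r(g^S)=\mathbf E\sum_l|\beta_l^S|^r$. By (\ref{eq:LS}), (\ref{eq:triangle}) and (\ref{eq:key}), the mutual information of $S$ and $X$ satisfies
\begin{equation}\label{eq:info}
I(S;X)=\sum_S\Ent(g^S)-\Ent(g)\le\sum_SN_2(g^S)=O(N_2+qD_2).
\end{equation}

We use this to show that $S$ predicts the directions in which $g$ varies. Let $S_j$ be the indicator of $j\in S$, and let $w_j=\mathbf E[b_j^2\mid S_{-j}]$. The $S_j$ are independent given $X$. The chain rule for entropy therefore gives
\begin{equation}\label{eq:predict}
I(S;X)\ge\sum_j\big(H(S_j\mid S_{-j})-H(S_j\mid X)\big)
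\ge q\,\mathbf E\sum_j\Big(b_j^2\ln\frac{b_j^2}{w_j}-b_j^2+w_j\Big).
\end{equation}
For the second inequality, note that the $j$-th difference of entropies is the expected relative entropy between Bernoulli laws with parameters $u=qb_j^2$ and $v=qw_j$. This relative entropy is at least $u\ln(u/v)-u+v$, which is nonnegative.

Define
\[
R(S)=\{j:\ w_j\ge\delta^2e^{-t-1}\}.
\]
Since $\mathbf E\sum_jw_j=N_2$, we have $\mathbf E|R(S)|\le e^{t+1}\delta^{-2}N_2$. If $j\notin R(S)$ and $b_j\ge\delta$, the corresponding summand on the right of (\ref{eq:predict}) is at least $tb_j^2$. If $b_j<\delta$, then $b_j^2\le\delta^{2-p}b_j^p$. Hence
\begin{equation}\label{eq:outside}
\mathbf E\sum_{j\notin R(S)}b_j^2\le\frac{I(S;X)}{qt}+\delta^{2-p}N_p.
\end{equation}

Now split each $g^S$ according to the values of the coordinates in $R(S)$. This decomposition satisfies (\ref{eq:s1}), and
\[
\sum N_r(h|Q)=\mathbf E\sum_{l\notin R(S)}|\beta_l^S|^r.
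\]
For $r=p$, inequalities (\ref{eq:triangle}) and (\ref{eq:key}) give (\ref{eq:s3}). For $r=2$, we combine them with (\ref{eq:info}), (\ref{eq:outside}) and $1/t\le q$ to get (\ref{eq:s2}).
\end{proof}

Averaging over a few coordinates makes $D_2$ and $D_p$ small enough to use the lemma. For $0<\kappa\le1$ put $\Phi_\kappa=N_2+\kappa N_p$.

\begin{lemma}\label{lem:halve}
Let $g\ge0$ and $0<\gamma,\kappa\le1$, and put $\kappa'=\kappa/(8C_0)$. There are $\sigma\in[0,\gamma]$ and decompositions of the functions $g_W$ such that
\[
\E_{W\sim\sigma}\sum\Phi_{\kappa'}(h|Q)\le\tfrac12\Phi_\kappa(g),\qquad
\E_{W\sim\sigma}\sum\codim(Q)\,\E h\le e^{C_1/\gamma}\kappa^{-C_1}\Phi_\kappa(g).
\]
\end{lemma}

\begin{proof}
The function $\phi(\sigma)=\E_{W\sim\sigma}\Phi_\kappa(g_W)$ is nonnegative, and
\[
-\phi'(\sigma)=\sum_j\E_W\big[\Phi_\kappa(g_{W\setminus\{j\}})-\Phi_\kappa(g_{W\cup\{j\}})\big]
\ge\E_W\big[D_2(g_W)+\kappa D_p(g_W)\big].
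\]
By the mean value theorem, the right side is at most $\Phi_\kappa(g)/\gamma$ for some $\sigma\in[0,\gamma]$. For this $\sigma$, apply Lemma~\ref{lem:step} to each $g_W$ with
\[
q=\frac{\gamma}{12C_0},\qquad t=\frac{12C_0}{q},\qquad\delta^{2-p}=\frac{\kappa}{12C_0},
\]
and average over $W$. Inequality (\ref{eq:s2}) gives $\E_W\sum N_2(h|Q)\le\Phi_\kappa(g)/4$. Inequality (\ref{eq:s3}) gives $\kappa\,\E_W\sum N_p(h|Q)\le2C_0\Phi_\kappa(g)$. Together they give the first claim. The second follows from (\ref{eq:s1}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\ge1$ be an integer. Put $\gamma=c/k$, $\kappa_i=(8C_0)^{-i}$ and
\[
L=e^{C_1/\gamma}\kappa_k^{-C_1}\le e^{C_2k/c}.
\]
We show by downward induction on $i=k,\dots,0$ that every nonnegative function $g$, on a cube of any dimension, satisfies
\begin{equation}\label{eq:ind}
\E_{W\sim(k-i)\gamma}K_\lambda(g_W)\le\big(2^{i-k}+2\lambda L\big)\Phi_{\kappa_i}(g).
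\end{equation}
For $i=k$ the trivial decomposition suffices.

For $i<k$, take $\sigma$ from Lemma~\ref{lem:halve} with $\kappa=\kappa_i$. Let $W_1\sim\sigma$ and $W_2\sim(k-i-1)\gamma$ be independent. By property 2, it is enough to prove the bound with $W=W_1\cup W_2$. Decompose $g_{W_1}$ as in the lemma, and apply the induction hypothesis to each piece inside its subcube. By properties 1 and 3,
\[
\E K_\lambda(g_W)\le\lambda L\,\Phi_{\kappa_i}(g)+\big(2^{i+1-k}+2\lambda L\big)\cdot\tfrac12\Phi_{\kappa_i}(g),
\]
which is (\ref{eq:ind}).

Since $\Phi_1\le2N_p$, the case $i=0$ gives
\[
\E_{W\sim c}K_\lambda(g_W)\le2\big(2^{-k}+2\lambda e^{C_2k/c}\big)N_p(g).
\]
This also holds for $k=0$. Taking $k=\lfloor c\ln(1/\lambda)/(2C_2)\rfloor$ proves (\ref{eq:main}).
\end{proof}

\section{Proof of inequality (\ref{eq:key})}\label{sec:key}

We keep the notation from the proof of Lemma~\ref{lem:step}. For $j\ne l$ let $\beta_{l,j}$ be the conditional mean of $2X_l-1$ given all coordinates other than $j$ and $l$. Put
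\[
\eps_{jl}=|\beta_l-\beta_{l,j}|,\qquad \Gamma_l=\sum_{j\ne l}\eps_{jl}^2\,(b_l+\eps_{jl})^{r-2},
\]
where terms with $\eps_{jl}=0$ are omitted. These quantities are functions of $X_{-l}$.

\begin{lemma}\label{lem:dissipation}
$\displaystyle\mathbf E\sum_l\Gamma_l\le\frac{2}{r(r-1)}D_r(g)$.
\end{lemma}

\begin{proof}
We have $N_r(g_{\{j\}})=\mathbf E\sum_{l\ne j}|\beta_{l,j}|^r$, so
\[
D_r(g)\ge\sum_l\sum_{j\ne l}\mathbf E\big[|\beta_l|^r-|\beta_{l,j}|^r\big].
\]
Expand $|\cdot|^r$ around $\beta_{l,j}$. The linear term has mean zero, because $\beta_{l,j}$ is a conditional expectation of $\beta_l$. Between the two points the second derivative is at least $r(r-1)(b_l+\eps_{jl})^{r-2}$.
\end{proof}

The next lemma plays the role of the symmetry of second derivatives. It bounds the effect of $x_l$ on $b_j$ by the effect of $x_j$ on $\beta_l$.

\begin{lemma}\label{lem:symmetry}
If $g(x)>0$ and $b_l(x)\le1/2$, then $|b_j(x)-b_j(x^l)|\le6\,\eps_{jl}(x)$ for all $j\ne l$.
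\end{lemma}

\begin{proof}
Let $u,u',v,v'$ be the values of $g$ at $x,x^l,x^j,(x^j)^l$, and let $m$ be their sum. The assumptions give $u,u'>0$. Direct calculation shows that
\[
\eps_{jl}=\frac{2|uv'-u'v|}{(u+u')\,m},\qquad
|b_j(x)-b_j(x^l)|\le\frac{2|uv'-u'v|}{(u+v)(u'+v')}.
\]
Moreover,
\[
(u+v)(u'+v')\ge uu'\Big(1+\frac vu+\frac{v'}{u'}\Big)\ge\frac{uu'\,m}{u+u'}.
\]
So the claim holds with the constant $(u+u')^2/(uu')=4/(1-b_l^2)\le16/3$.
\end{proof}

We also need to know how far independent observations move the conditional mean of a random sign. Suppose an observation has law $P_+$ or $P_-$ according to the sign. Define its \emph{strength} by
\[
s_r=\sum_\omega\frac{P_+(\omega)+P_-(\omega)}2\,|\xi(\omega)|^r,\qquad\text{where }\ \xi=\frac{P_+-P_-}{P_++P_-}.
\]

\begin{lemma}\label{lem:observe}
Let a random sign have mean $\beta$. Let $\beta'$ be its conditional mean given finitely many observations, indexed by $j$, which are independent given the sign. Then for every set $J$ of indices,
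\[
\mathbf E|\beta'-\beta|^r\le16\sum_{j\notin J}s_r(j)+16\Big(16\sum_{j\in J}s_2(j)\Big)^{r/2}.
\]
\end{lemma}

\begin{proof}
Reveal the observations one at a time. If the current conditional mean is $a$, the outcome $\omega$ has probability $\frac12(P_++P_-)(1+a\xi)$. It changes the mean by $\xi(1-a^2)/(1+a\xi)$, which is at most $2|\xi|$ in absolute value. So the increment has $r$-th moment at most $8s_r$. The von Bahr--Esseen inequality \cite{vBE} states that $\mathbf E|\sum Y_j|^r\le2\sum\mathbf E|Y_j|^r$ for martingale differences $Y_j$ and $1\le r\le2$. This proves the lemma for $J=\emptyset$.

In general, regard the observations in $J$ as a single one. The case just proved, with $\beta=0$ and $r=2$, shows that it has $s_2\le16\sum_{j\in J}s_2(j)$. By Jensen's inequality, $s_r\le s_2^{r/2}$. Applying the first case again finishes the proof.
\end{proof}

Now condition on a value of $X_{-l}$ for which $b_l\le1/2$. The indicators $S_j$ are observations of the sign $2X_l-1$, independent given that sign. The observation $S_l$ has strength zero, since $b_l$ does not depend on $X_l$.

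For $j\ne l$, the two laws of $S_j$ are Bernoulli with parameters $qb^2$ and $qb'^2$, where $b,b'$ are the values of $b_j$ at the two ends of the edge. Let $m^2=(b^2+b'^2)/2\le1$. The outcome $1$ has weight $qm^2$ and $|\xi|\le|b-b'|/m$. The outcome $0$ has $|\xi|\le2q|b-b'|$. By Lemma~\ref{lem:symmetry},
\[
s_r(j)\le3q\,|b-b'|^r\le108\,q\,\eps_{jl}^r,
\]
and the same bound holds with $2$ in place of $r$.

Take $J=\{j\ne l:\ \eps_{jl}\le b_l\}$. By the definition of $\Gamma_l$,
\[
\sum_{j\notin J,\ j\ne l}\eps_{jl}^r\le2\Gamma_l,\qquad\sum_{j\in J}\eps_{jl}^2\le2\,b_l^{2-r}\,\Gamma_l.
\]
Lemma~\ref{lem:observe} then gives, with an absolute constant $C$,
\[
\mathbf E\big[Z_l^r\mid X_{-l}\big]\le C\Big(q\Gamma_l+(q\Gamma_l)^{r/2}\,(b_l^r)^{1-r/2}\Big).
\]
This also holds when $b_l>1/2$, since then $Z_l=0$. Summing over $l$ and using H\"older's inequality,
\[
\mathbf E\sum_lZ_l^r\le C\,q\,\mathbf E\sum_l\Gamma_l+C\Big(q\,\mathbf E\sum_l\Gamma_l\Big)^{r/2}N_r(g)^{1-r/2}.
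\]
Together with Lemma~\ref{lem:dissipation}, this proves (\ref{eq:key}). \qed

\end{document}
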